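\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\slt}{\mathfrak{sl}_2(\C)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{A continuum of isospectral bi-Lipschitz metrics\\ on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an isospectral set on a closed surface can be uncountable if
the metric is allowed to have bounded measurable coefficients. Every conformal
class on the two-torus contains a continuum of mutually non-isometric metrics
with the same Laplace spectrum and the same Bloch spectra. The conformal
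factors depend on one variable and take two values, which may be as close as we
wish. They miss having bounded variation by an arbitrarily small margin. For
the Bloch spectra this is optimal: a two-valued factor of bounded variation is
determined, among all factors depending on one variable, up to translation and
finitely many possibilities. The construction also gives arbitrarily large
finite isospectral families of smooth metrics in every
$C^\infty$-neighbourhood of a flat metric. Whether a smooth isospectral set
can be infinite remains open.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{s0}

Osgood, Phillips and Sarnak \cite{OPS} proved that the smooth metrics on a
closed surface with a given Laplace spectrum form a compact set modulo
isometries. It is a long-standing question whether this set is finite; see
\cite{Sa} and the survey \cite{Go}. Among hyperbolic metrics it is finite by a
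theorem of McKean \cite{McK}, and its size is bounded in terms of the genus
\cite{Bu}. Metrics of negative curvature, and more generally Anosov metrics on
surfaces, have no non-trivial isospectral deformations \cite{GK,PSU}. In the
other direction, the constructions of Vign\'eras \cite{Vi} and Sunada
\cite{Su} give isospectral surfaces which are not isometric. Brooks, Gornet
and Gustafson \cite{BGG} obtained families of size $\gamma^{c\log\gamma}$ for
a sequence of genera $\gamma\to\infty$. Infinite families exist in higher
dimensions \cite{GW}. To our knowledge, all published families on closed
surfaces are finite, and they become large only when the genus does.

The question makes sense without smoothness. A metric tensor with measurable
coefficients, bounded above and below by multiples of a smooth one, will be
called \emph{bi-Lipschitz}. Its Laplacian is defined by the Dirichlet form and
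has discrete spectrum. This is the usual class for composite media. In this
paper we answer the finiteness question in the negative for bi-Lipschitz
metrics.

Up to a change of scale, every flat two-torus is $\T=\R^2/\Gamma$, where
$\Gamma$ is generated by $(0,L)$ and $(1,\tau)$ for some $L>0$, $\tau\in\R$.
We consider the \emph{layered} metrics
\begin{equation}\label{metric}
g_\rho=\rho(x)(dx^2+dy^2),\qquad \rho>0,\quad \rho,\ \rho^{-1}\in
L^\infty(\R/\Z).
\end{equation}
The \emph{Bloch spectrum} of $g_\rho$ at $\xi\in\R^2$ is the sequence of
eigenvalues, counted with multiplicity, of the problem
\begin{equation}\label{bloch}
-u_{xx}-u_{yy}=\la\rho u,\qquad
u(z+\gamma)=e^{i\xi\cdot\gamma}u(z)\quad(\gamma\in\Gamma).
\end{equation}
For $\xi=0$ it is the Laplace spectrum of $(\T,g_\rho)$. Isometries are
understood in the weakest sense, as bijections which preserve the length
distance.

\begin{theorem}\label{tA}
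Let $0<\alpha<\beta$, and let $\omega$ be any positive function such that
$\omega(h)/h\to\infty$ as $h\downarrow0$. There are functions
$\rho_\e:\R/\Z\to\{\alpha,\beta\}$, indexed by $\e\in\{\pm1\}^\N$, such that
on every flat torus $\T$ the metrics $g_\e=g_{\rho_\e}$ have the following
properties.
\begin{itemize}
\item[a)] All $g_\e$ have the same Laplace spectrum. More generally, for each
$\xi$ they have the same Bloch spectrum.
\item[b)] The metrics $g_\e$ and $g_{\e'}$ are isometric if and only if
$\e'=\pm\e$. If $\e'$ differs from each of $\e$ and $-\e$ in infinitely many
places, they are not even locally isometric.
\item[c)] The map $\e\mapsto\rho_\e\in L^1(\R/\Z)$ is continuous, and
\[
\|\rho_\e(\cdot+h)-\rho_\e\|_{L^1}\le(\beta-\alpha)\,\omega(h)
\]
for all sufficiently small $h>0$.
\end{itemize}
\end{theorem}

So every conformal class on the torus contains a Cantor set of mutually
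non-isometric isospectral metrics, as close to the flat metric in $L^\infty$
as we wish. The choice $\omega(h)=h\log(1/h)$ gives $\rho_\e\in W^{s,p}$
whenever $sp<1$. By b), the examples cannot be explained by a common
Riemannian covering, as those of \cite{Vi,Su} are.

If we stop the construction after finitely many steps, we can keep the metrics
smooth.

\begin{theorem}\label{tB}
For every $K$, every $C^\infty$-neighbourhood of a flat metric on the two-torus
contains $K$ smooth metrics which are conformal to it, isospectral and mutually
non-isometric.
\end{theorem}

Hence the size of a smooth isospectral set is not bounded in terms of the
topology, the conformal class, or bounds for the injectivity radius, the
curvature and its derivatives. It is unbounded on a $C^\infty$-compact set of
metrics. We stress that we do not obtain an infinite family of smooth, or even
continuous, metrics, and that our family is totally disconnected. The
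finiteness question for smooth metrics and the existence of isospectral
deformations on surfaces are not settled here.

The last result shows that for the Bloch spectra the condition on $\omega$ in
Theorem~\ref{tA} cannot be weakened. Recall that a two-valued function
satisfies c) with $\omega(h)=Ch$ exactly when it has bounded variation, that
is, finitely many jumps.

\begin{theorem}\label{tC}
Let $\rho$ take two values and have $2N$ jumps on $\R/\Z$, where
$1\le N<\infty$. Then, up to translations and null sets, there are at most
$N!\,(N-1)!$ functions $\rho'$ as in \eqref{metric} such that $g_\rho$ and
$g_{\rho'}$ have the same Bloch spectrum for every $\xi$.
\end{theorem}

Separation of variables turns \eqref{bloch} into a Hill equation for each
transverse wave number. A single Hill operator has a large isospectral set,
generically an infinite-dimensional torus \cite{MT}. The difficulty is that one
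change of the coefficient must serve all the wave numbers at once. We take for
$\{\rho=\alpha\}$ a Cantor set of positive measure of the form
$T_1+T_2+\dots$, where each $T_n$ has three points, and we replace any
collection of the summands $T_n$ by $-T_n$.

Two classical ideas enter. The first is that the sums $A+B$ and $A-B$ have
Fourier transforms of equal modulus; see Rosenblatt and Seymour \cite{RS}. In
our problem this says that the spectral gaps agree to first order in
$\beta-\alpha$. The second is that the trace of a word in two matrices from
$SL_2$ does not change when the word is read backwards. Trace identities of
this kind were studied by Horowitz \cite{Ho}, and Randol \cite{Ra} used
Horowitz's results to show that the length spectrum of a hyperbolic surface has
unbounded multiplicities. When the translates which make up the sum are
disjoint, the second idea turns the first-order agreement into an exact one. It
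does so independently on each of infinitely many scales.

The underlying statement about linear systems is formulated in
Section~\ref{s1} and proved in Section~\ref{s4}. Theorems~\ref{tA} and \ref{tB}
are derived from it in Section~\ref{s2}, using the geometric facts collected in
Section~\ref{s3}. Theorem~\ref{tC} is proved in Section~\ref{s5}.

\section{The main theorem}\label{s1}

Fix positive numbers $\delta_n$, $n\ge1$, such that
\begin{equation}\label{delta}
\delta_1\le\tfrac1{20},\qquad \delta_{n+1}\le\tfrac1{10}\,\delta_n .
\end{equation}
Define $l_0=\frac12$ and $l_{n-1}=3l_n+3\delta_n$. Then
\begin{equation}\label{length}
3^nl_n=\frac12-\sum_{m=1}^n3^m\delta_m\ge\frac12-\frac3{14}=\frac27,
\end{equation}
so all $l_n$ are positive. Put
\[
I_n=\Big[-\frac{l_n}2,\frac{l_n}2\Big],\qquad
T_n=\Big\{-l_n-\frac{3\delta_n}2,\ -\frac{\delta_n}2,\
l_n+\frac{3\delta_n}2\Big\}.
\]
The set $T_n+I_n$ consists of three disjoint subintervals of $I_{n-1}$, and it
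contains both end points of $I_{n-1}$. From left to right, the two gaps between
them have lengths $\delta_n$ and $2\delta_n$. In $-T_n+I_n$ the two gaps come
in the opposite order.

For a sequence of signs $\e=(\e_1,\e_2,\dots)$ let
\[
S_\e^n=\e_1T_1+\dots+\e_nT_n,\qquad E_\e^n=S_\e^n+I_n,\qquad
E_\e=\bigcap_{n\ge1}E_\e^n ,
\]
and let $E^0_\e=I_0$. The sets $E_\e^n$ decrease with $n$. The $3^n$ components
of $E_\e^n$ will be called \emph{intervals of level $n$}. When convenient we
regard $E^n_\e$ and $E_\e$ as subsets of $\R/\Z$, or as periodic subsets of
$\R$.

Let $Z$ be an integrable function on an interval $[a,b]$ with values in $\slt$.
Its \emph{transfer matrix} is $\Psi(b)\in SL_2(\C)$, where $\Psi'=Z\Psi$ and
$\Psi(a)$ is the identity. If $[a,b]=[-\frac12,\frac12]$, we denote the trace
of the transfer matrix by $\Delta[Z]$.

\begin{theorem}\label{main}
Let $X\in\slt$.
\begin{itemize}
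\item[i)] Let $N\ge1$ and $Y\in L^1(I_N,\slt)$. Define $Z^N_\e(x)=Y(x-t)$ for
$x\in t+I_N$, $t\in S^N_\e$, and $Z^N_\e(x)=X$ for $x\notin E^N_\e$. Then
$\Delta[Z^N_\e]$ does not depend on $\e$.
\item[ii)] Let $Y\in\slt$. Define $Z_\e=Y$ on $E_\e$ and $Z_\e=X$ outside
$E_\e$. Then $\Delta[Z_\e]$ does not depend on $\e$.
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{s4}.

\medskip\noindent
{\it Remarks.} 1) The sets $E_\e$ do not depend on $X$ and $Y$. These matrices
may therefore contain any number of spectral parameters.

2) The number three plays no special role. The proof works for any finite sets
$T_n$ such that the intervals $t+I_n$, $t\in T_n$, are disjoint, lie in
$I_{n-1}$ and cover its end points.

\section{Application to the Laplacian on the torus}\label{s2}

For $\rho$ as in \eqref{metric} consider the equation
\begin{equation}\label{hill}
-v''+\eta^2v=\la\rho v .
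\end{equation}
Its \emph{discriminant} is
\[
\Delta_\rho(\la,\eta)=\Delta[Z],\qquad
Z(x)=\begin{pmatrix}0&1\\ \eta^2-\la\rho(x)&0\end{pmatrix}.
\]
It is an entire function of $\la$ and $\eta^2$.

\begin{lemma}\label{disc}
The metrics $g_\rho$ and $g_{\rho'}$ have the same Bloch spectrum for every
$\xi$ if and only if $\Delta_\rho=\Delta_{\rho'}$.
\end{lemma}

\begin{proof}
For real $\eta$ and $\theta$ let $\sigma_\rho(\eta,\theta)$ be the sequence of
eigenvalues of \eqref{hill} under the condition $v(x+1)=e^{i\theta}v(x)$.
Expansion in a Fourier series in $y$ shows that the Bloch spectrum at $\xi$ is
the union, with multiplicities, of the sequences
\begin{equation}\label{union}
\sigma_\rho\Big(\xi_2+\frac{2\pi m}L,\ \xi_1-\frac{2\pi m\tau}L\Big),
\qquad m\in\Z .
\end{equation}
A number $\la$ belongs to $\sigma_\rho(\eta,\theta)$ if and only if
$\Delta_\rho(\la,\eta)=2\cos\theta$. If $\theta\notin\pi\Z$, such an eigenvalue
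is simple, because the transfer matrix over a period has the distinct
eigenvalues $e^{\pm i\theta}$.

Suppose that $\Delta_\rho=\Delta_{\rho'}$. Then
$\sigma_\rho(\eta,\theta)=\sigma_{\rho'}(\eta,\theta)$ for
$\theta\notin\pi\Z$. By the min-max principle the $j$-th eigenvalue is a
continuous function of $\theta$. So the equality holds, with multiplicities,
for all $\theta$, and the Bloch spectra agree.

Conversely, suppose that the Bloch spectra agree. The set
$U=\{(\la,\eta)\in\R^2:|\Delta_\rho(\la,\eta)|<2\}$ is open and non-empty. For
a point of $U$ write $\Delta_\rho(\la,\eta)=2\cos\theta$ and take
$\xi=(\theta,\eta)$. By \eqref{union} there is $m\in\Z$ such that
$\Delta_{\rho'}(\la,\eta+b)=2\cos(\theta-c)$, where $b=2\pi m/L$ and
$c=b\tau$. Hence
\begin{equation}\label{baire}
\big(\Delta_{\rho'}(\la,\eta+b)-\Delta_\rho(\la,\eta)\cos c\big)^2
=\big(4-\Delta_\rho(\la,\eta)^2\big)\sin^2c .
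\end{equation}
By Baire's theorem there is one $m$ for which \eqref{baire} holds on a
non-empty open set, and therefore identically. For $\la=0$ both discriminants
are the function $2\cosh\eta$. For real $\eta\ne0$ the right-hand side is then
non-positive, so both sides vanish. Thus $\sin c=0$ and
$\cosh(\eta+b)=\pm\cosh\eta$ for all $\eta$. This forces $m=0$, and
\eqref{baire} becomes $\Delta_{\rho'}=\Delta_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}]
Choose the numbers $\delta_n$ so that \eqref{delta} holds and
\[
\omega(h)\ge3^{n+2}h\qquad\text{for }0<h\le\delta_n .
\]
Let $\rho_\e=\alpha$ on $E_\e$ and $\rho_\e=\beta$ outside $E_\e$. Assertion a)
follows from Theorem~\ref{main}~ii) and Lemma~\ref{disc}. Assertion c) follows
from Lemma~\ref{measure} below.

We prove b). Since $E_{-\e}=-E_\e$, the map $z\mapsto-z$ is an isometry between
$g_\e$ and $g_{-\e}$. For the converse we lift the metrics to $\R^2$. Let
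$d_\e$ be the length distance, that is, the infimum of
$\int\sqrt{\rho_\e}\,|dz|$ over Lipschitz curves with given end points. It lies
between $\sqrt\alpha$ and $\sqrt\beta$ times the Euclidean distance. We claim
that for almost every $z=(x,y)$
\begin{equation}\label{mdiff}
\lim_{t\downarrow0}\frac{d_\e(z,z+tw)}t=\sqrt{\rho_\e(x)}\,|w|
\qquad\text{for all }w\in\R^2 .
\end{equation}
If $x\notin E_\e$, this is clear, since $E_\e$ is closed. Let $x\in E_\e$ be a
point of density of $E_\e$. The lower bound holds because $\rho_\e\ge\alpha$.
The upper bound is given by the straight segment. Indeed, a vertical segment
lies in $E_\e\times\R$, and a segment of any other fixed direction lies there
except for a part of length $o(t)$. This proves the claim.

Now let $F$ be a homeomorphism from a disc $D$ which meets $E_\e\times\R$ onto
an open subset of $\R^2$, and suppose that it locally takes $d_\e$ to
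$d_{\e'}$. Then $F$ is locally bi-Lipschitz. So it is differentiable almost
everywhere, and $F^{\pm1}$ preserve null sets. By \eqref{mdiff},
\[
\rho_{\e'}(F(z))\,|dF(z)w|^2=\rho_\e(z)\,|w|^2
\]
for almost all $z$ and all $w$. Thus $F$ or its complex conjugate is
$1$-quasiconformal, and hence holomorphic \cite{Ah}. The continuous function
$|\det dF|=\rho_\e/(\rho_{\e'}\circ F)$ takes only the values $1$,
$\alpha/\beta$ and $\beta/\alpha$, so it is constant. By Lemma~\ref{measure},
$\rho_\e$ takes each of its two values on a subset of $D$ of positive measure.
Therefore the constant is $1$. So $F$ is a Euclidean motion, and
$\rho_{\e'}\circ F=\rho_\e$ almost everywhere.

By Lemma~\ref{measure} again, $E_\e\times\R$ is the support of the restriction
of Lebesgue measure to it, and the same is true for $\e'$. Hence $F$ maps
$D\cap(E_\e\times\R)$ onto $F(D)\cap(E_{\e'}\times\R)$. All segments contained
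in $E_{\e'}\times\R$ are vertical, since $E_{\e'}$ is nowhere dense. So the
first component of $F$ is $\pm x+c$. The projection of $D$ to the $x$-axis
contains an interval of some level $n$, and Lemma~\ref{read} gives
$\e'_m=\pm\e_m$ for all $m>n$, with one common sign. This proves the statement
about local isometries. An isometry of the tori lifts to $\R^2$, and then we
may take $D$ so large that $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
Choose $N$ with $2^{N-1}\ge K$. Let $\varphi\in C^\infty(\R)$ be positive in
the interior of $I_N$ and zero elsewhere. For $\e\in\{\pm1\}^N$ and $s>0$ put
\[
\rho_{\e,s}(x)=1+s\sum_{t\in S^N_\e+\Z}\varphi(x-t).
\]
For each $s$ the corresponding metrics are isospectral, by
Theorem~\ref{main}~i) and Lemma~\ref{disc}. They tend to the flat metric in
$C^\infty$ as $s\to0$. An isometry between two of them is a conformal or
anticonformal automorphism of $\T$, so it lifts to a Euclidean motion. This
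motion takes the union of vertical strips $E^N_\e\times\R$ to
$E^N_{\e'}\times\R$. Hence $E^N_{\e'}=\pm E^N_\e+c$, and $\e'=\pm\e$ by
Lemma~\ref{read}. The $2^{N-1}$ metrics with $\e_1=1$ are as required.
\end{proof}

\noindent
{\it Remark.} We have shown that $\sigma_{\rho_\e}(\eta,\theta)$ is independent
of $\e$ for each $\eta$ and $\theta$ separately. So the metrics $g_\e$ are also
isospectral on the cylinder $\R/\Z\times[0,L]$, with Dirichlet or Neumann
conditions. The same holds on the Klein bottle and the M\"obius band obtained
from the gluing $(x,y)\sim(x+1,-y)$, where the modes which are even and odd in
$y$ correspond to $\theta=0$ and $\theta=\pi$. For a given $\e$, only countably
many $\e'$ agree with $\e$ or $-\e$ from some place on. So the local statement
in b) gives a continuum of isometry classes on each of these surfaces.

\section{Properties of the sets $E_\e$}\label{s3}

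The end points of an interval of any level belong to $E_\e$. Hence the
components of the complement of $E_\e$ in $\R/\Z$, which we call gaps, are the
following: one gap of length $\frac12$ and, for every $m\ge1$, one gap of
length $\delta_m$ and one of length $2\delta_m$ inside each interval of level
$m-1$. The latter are the \emph{gaps of level $m$}. Their total length is
$3^m\delta_m$. By \eqref{delta}, the length of a gap determines its level.

\begin{lemma}\label{measure}
\begin{itemize}
\item[i)] The set $E_\e$ is closed and nowhere dense. Every open interval which
meets it does so in a set of positive measure.
\item[ii)] The map $\e\mapsto\mathbf 1_{E_\e}\in L^1(\R/\Z)$ is continuous.
\item[iii)] If $\delta_{n+1}<h\le\delta_n$, then
$|E_\e\triangle(E_\e+h)|\le3^{n+2}h$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Since $l_n\to0$, the set $E_\e$ contains no interval, and every
neighbourhood of a point of $E_\e$ contains an interval of some level $n$. The
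parts of $E_\e$ in the intervals of level $n$ are translates of one another. So
each has measure $3^{-n}|E_\e|$, and $|E_\e|\ge\frac27$ by \eqref{length}.

ii) If $\e$ and $\e'$ agree in the first $n$ places, then
$E^n_\e=E^n_{\e'}$. Hence
$|E_\e\triangle E_{\e'}|\le2\sum_{m>n}3^m\delta_m$, which tends to zero.

iii) Passing to complements we get
\[
|E_\e\triangle(E_\e+h)|\le\sum_G|G\triangle(G+h)|\le2\sum_G\min(|G|,h),
\]
where $G$ runs over the gaps. There are $3^{n+1}$ gaps of level at most $n+1$,
counting the gap of length $\frac12$. By \eqref{delta} the other gaps have
total length at most $\frac37\,3^{n+1}\delta_{n+1}$. So the right-hand side is
at most $\frac{20}7\,3^{n+1}h\le3^{n+2}h$.
\end{proof}

In the next lemma the sets are regarded as periodic subsets of $\R$.

\begin{lemma}\label{read}
Let $f(x)=\kappa x+c$ with $\kappa=\pm1$. Let $J$ be an interval which contains
an interval of level $n$ of $E_\e$. If $f(E_\e\cap J)=E_{\e'}\cap f(J)$, then
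$\e'_m=\kappa\e_m$ for all $m>n$. If $n\le N$ and the hypothesis holds for
$E^N_\e$, $E^N_{\e'}$ in place of $E_\e$, $E_{\e'}$, then the conclusion holds
for $n<m\le N$.
\end{lemma}

\begin{proof}
For such an $m$, the interval $J$ contains an interval of level $m-1$. This
contains a gap of length $\delta_m$ and a gap of length $2\delta_m$ at distance
$l_m$ from each other. The longer gap lies to the right exactly when $\e_m=1$.
The images of these gaps under $f$ are gaps of the second set with the same
lengths, so they have level $m$. They lie in the same interval of level $m-1$,
since otherwise two whole intervals of level $m$ would lie between them. Their
order is therefore given by $\e'_m$, and $\e'_m=\kappa\e_m$.
\end{proof}

\section{Proof of the main theorem}\label{s4}

For two $2\times2$ matrices we write $A\sim A'$ if they have the same diagonal
entries. The following lemma is the form of the reversal identity which we
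need. In the language of scattering theory it says that the transmission
through a row of identical obstacles depends on the obstacle only through its
own transmission coefficients, and does not change when the order of the
spacings is reversed.

\begin{lemma}\label{word}
Let $A,A'\in SL_2(\C)$ satisfy $A\sim A'$, and let $D_1,\dots,D_k$ be diagonal
matrices. Then
\[
AD_1A\cdots D_kA\ \sim\ A'D_1A'\cdots D_kA'\ \sim\ A'D_kA'\cdots D_1A' .
\]
\end{lemma}

\begin{proof}
A diagonal entry of the first product is a sum of monomials, indexed by closed
walks on the set $\{1,2\}$. A closed walk passes from $1$ to $2$ as often as
from $2$ to $1$. So each monomial contains $A_{12}$ and $A_{21}$ to the same
power. Since $A_{12}A_{21}=A_{11}A_{22}-1$, the entry depends on $A$ only
through $A_{11}$ and $A_{22}$. This proves the first relation.

Transposition does not change the diagonal. So the third product has the same
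diagonal as $A'^{\,T}D_1A'^{\,T}\cdots D_kA'^{\,T}$. Since $A'^{\,T}\sim A'$,
the first relation now gives the second.
\end{proof}

\noindent
{\bf Step 1.} We prove i). The trace depends continuously on $X$, so we may
assume that $X$ is diagonalisable. Conjugating $X$ and $Y$ by one constant
matrix, we may assume that $X$ is diagonal.

For $0\le n\le N$, the restrictions of $Z^N_\e$ to the intervals of level $n$
are translates of one another. Let $A_n(\e)\in SL_2(\C)$ be their common
transfer matrix. The matrix $A_N(\e)$ is the transfer matrix of $Y$ and does
not depend on $\e$. Writing $A=A_n(\e)$, we have
\[
A_{n-1}(\e)=
\begin{cases}
A\,e^{2\delta_nX}A\,e^{\delta_nX}A,&\e_n=1,\\
A\,e^{\delta_nX}A\,e^{2\delta_nX}A,&\e_n=-1 .
\end{cases}
\]
Let $\e$ and $\e'$ be any two sequences of signs. By Lemma~\ref{word}, the
relation $A_n(\e)\sim A_n(\e')$ implies $A_{n-1}(\e)\sim A_{n-1}(\e')$, whether
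or not $\e_n=\e'_n$. Descending from $n=N$ we get $A_0(\e)\sim A_0(\e')$.
Finally,
\[
\Delta[Z^N_\e]=\tr\big(e^{X/4}A_0(\e)\,e^{X/4}\big)
\]
depends only on the diagonal of $A_0(\e)$. This proves i).

\medskip\noindent
{\bf Step 2.} We prove ii). Apply i) with the constant function $Y$. The sets
$E^N_\e$ decrease to $E_\e$, so $Z^N_\e\to Z_\e$ in $L^1$ as $N\to\infty$. By
Duhamel's formula and Gronwall's inequality, the transfer matrices of two
coefficients $Z$ and $Z'$ differ in norm by at most
\[
\|Z-Z'\|_{L^1}\exp\big(\|Z\|_{L^1}+\|Z'\|_{L^1}\big).
\]
Hence $\Delta[Z_\e]=\lim_N\Delta[Z^N_\e]$, and this does not depend on $\e$.
\qed

\section{Proof of Theorem \ref{tC}}\label{s5}

Let $\rho=\alpha$ on $E$ and $\rho=\beta$ outside $E$, where $\alpha\ne\beta$
and $E\subset\R/\Z$ is a union of $N$ disjoint closed intervals of positive
length. Let $g_{\rho'}$ have the same Bloch spectra as $g_\rho$. By
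Lemma~\ref{disc}, $\Delta_{\rho'}=\Delta_\rho$. We examine the discriminant in
three regimes.

\begin{lemma}\label{values}
There is a measurable set $E'$ with $|E'|=|E|$ such that, almost everywhere,
$\rho'=\alpha$ on $E'$ and $\rho'=\beta$ outside $E'$.
\end{lemma}

\begin{proof}
Take $\eta,s>0$ and $\la=-s\eta^2$, and put $q=1+s\rho'$. The substitution
$v'=\eta wv$ turns equation \eqref{hill} for $\rho'$ into
$w'=\eta(q-w^2)$. The period map of this equation takes the interval
$[1,\|q\|_\infty^{1/2}]$ into itself. So there is a periodic solution $w\ge1$,
and
\[
\Delta_{\rho'}(-s\eta^2,\eta)=2\cosh\Big(\eta\int_0^1w\,dx\Big).
\]
For any smooth periodic function $w_0\ge1$ we have
\[
\eta^{-1}(w-w_0)'+(w+w_0)(w-w_0)=q-w_0^2-\eta^{-1}w_0' .
\]
Multiply this by the sign of $w-w_0$ and integrate over a period. The first
term integrates to zero, and we get
\[
2\|w-w_0\|_{L^1}\le\|q-w_0^2\|_{L^1}+\eta^{-1}\|w_0'\|_{L^1}.
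\]
Let $\eta\to\infty$, and then let $w_0\to\sqrt q$ in $L^2$. It follows that
\[
\lim_{\eta\to\infty}\eta^{-1}\log\Delta_{\rho'}(-s\eta^2,\eta)
=\int_0^1\sqrt{1+s\rho'}\,dx .
\]
The same formula holds for $\rho$. Expanding in powers of $s$ we see that
$\rho$ and $\rho'$ have the same moments. Both are bounded, so they have the
same distribution.
\end{proof}

The next step is a form of the classical fact that the gaps of a Hill operator
with a small potential are given, to first order, by the moduli of its Fourier
coefficients.

\begin{lemma}\label{number}
Up to a null set, $E'$ is a union of exactly $N$ disjoint closed intervals of
positive length.
\end{lemma}

\begin{proof}
Put $k^2=\beta\la-\eta^2$ and $t=(\alpha-\beta)\la$. This is an invertible
linear change of the variables $(\la,\eta^2)\in\C^2$. Equation \eqref{hill}
becomes $-v''=(k^2+t\mathbf 1_E)v$. Iterating Duhamel's formula twice, we find
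that the coefficient of $t^2$ in its discriminant is
\[
\frac1{k^2}\iint_{0<x<x'<1}\mathbf 1_E(x)\mathbf 1_E(x')\,
\sin k(x'-x)\,\sin k(1-x'+x)\,dx\,dx' .
\]
For $k=\pi n$, $n\ge1$, this equals
\[
\frac{(-1)^{n+1}}{4\pi^2n^2}\big(|E|^2-|c_n(E)|^2\big),\qquad
c_n(E)=\int_Ee^{-2\pi inx}\,dx .
\]
The same holds for $E'$, and $|E'|=|E|$. So $|c_n(E')|=|c_n(E)|$ for all
$n\in\Z$. By Parseval's identity, for small $h>0$,
\[
|E'\triangle(E'+h)|=\sum_{n\in\Z}|c_n(E')|^2\,|e^{2\pi inh}-1|^2
=|E\triangle(E+h)|=2Nh .
\]
Hence $\mathbf 1_{E'}$ has total variation $2N$, which is the assertion.
\end{proof}

\begin{lemma}\label{lengths}
The lengths of the components of $E'$ and of $E$ agree up to a permutation. So
do the lengths of the components of their complements.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_N$ be the lengths of the components of $E$, and let
$b_1,\dots,b_N$ be those of its complement. We use the independent variables
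$p^2=\alpha\la-\eta^2$ and $r^2=\eta^2-\beta\la$, with $p,r>0$. The transfer
matrices over the two kinds of intervals are
\[
A_j=\begin{pmatrix}\cos pa_j&p^{-1}\sin pa_j\\-p\sin pa_j&\cos pa_j
\end{pmatrix},\qquad B_j=e^{rb_j}\Pi_++e^{-rb_j}\Pi_-,
\]
where
\[
\Pi_\pm=\frac12\begin{pmatrix}1&\pm r^{-1}\\ \pm r&1\end{pmatrix}.
\]
Fix $p$ and let $r\to\infty$. In the trace of the product of all these
matrices, the terms which contain $\Pi_-$ are exponentially small compared with
$e^{r(1-|E|)}$. Since $\Pi_+$ has rank one, the remaining term is
\[
e^{r(1-|E|)}\prod_{j=1}^N\tr(A_j\Pi_+)
=e^{r(1-|E|)}\prod_{j=1}^N
\Big(\cos pa_j+\frac{r^2-p^2}{2rp}\sin pa_j\Big).
\]
Therefore
\[
\lim_{r\to\infty}\Big(\frac{2p}r\Big)^Ne^{-r(1-|E|)}\Delta_\rho
=\prod_{j=1}^N\sin pa_j .
\]
By Lemmas~\ref{values} and \ref{number} the left-hand side is the same for
$E'$. The smallest positive zero of the right-hand side is $\pi/\max_ja_j$.
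Dividing by the corresponding factor and repeating the argument, we recover all
the $a_j$ with their multiplicities. Exchanging the roles of $\alpha$ and
$\beta$ we recover the $b_j$.
\end{proof}

After a translation, a component of $E'$ of length $a_1$ starts at $0$. The set
$E'$ is then determined by the order of its other $N-1$ components and the
order of the $N$ components of its complement. This leaves at most
$N!\,(N-1)!$ possibilities, and Theorem~\ref{tC} is proved. \qed

\end{document}
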